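\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=blue]{hyperref}

\newtheorem{bigthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\bG}{\mathbf G}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Free factors of free profinite groups]
{The free factors of free profinite groups and the failure of
uniqueness for profinite Grushko decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}
\footnotesize
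\textsc{Abstract.}
We determine the profinite groups that occur as free factors of free
profinite groups of finite rank. They are the groups $A$ for which, for
some $n$, the function $K\mapsto |K|^n/|\Hom(A,K)|$ on finite groups takes
positive integer values and is monotone under inclusion. Such a factor
need not be free, and there are uncountably many of them. We deduce that
every free profinite group of finite rank is a free product of a bounded
number of freely indecomposable groups, so that Grushko decompositions of
finitely generated profinite groups are not unique. We also describe the
free factors of the profinite completion of every finitely generated
virtually free group.
\end{quote}

\vspace{14pt}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{s:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By the theorems of Grushko and Kurosh, a finitely generated group is a
free product of finitely many freely indecomposable groups, and these are
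unique up to isomorphism. The same is true of finitely generated pro-$p$
groups (\textit{cf.} \cite{Melnikov}), and for them much of the splitting
theory of groups acting on trees has been recovered. Herfort, Zalesskii
and Zapata \cite{HZZ} proved that a finitely generated pro-$p$ group with
a virtually free action on a pro-$p$ tree is the fundamental group of a
finite graph of finite $p$-groups; more general splitting theorems
followed in \cite{HZ}, \cite{WZ} and \cite{CZ}.

In the category of all profinite groups these methods already stop at the
first case, that of a free group $A\amalg B$. The factors are projective,
but projective profinite groups need not be free, and a free action on a
profinite tree does not tell the two kinds apart. Counting generators does
not help either, since the Grushko rank formula fails \cite{Lucchini}.
What is known concerns factors that come from a discrete group. If the
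closure of a finitely generated subgroup $H$ of a free group $F$ of finite
rank is a free factor of $\hF$, then $H$ is a free factor of $F$. This is
a theorem of Puder and Parzanchevski \cite{PP}, reproved by Wilton
\cite{Wilton} and extended to virtually free groups by Garrido and
Jaikin-Zapirain \cite{GJ}.

We determine all the free factors. Write $\hF_n$ for the free profinite
group of rank $n$. If $\hF_n=A\amalg B$, then
$|K|^n/|\Hom(A,K)|=|\Hom(B,K)|$ for every finite group $K$. So this
quotient is a positive integer, and it cannot increase when $K$ is
replaced by a subgroup. These two conditions turn out to be sufficient.

\begin{bigthm}\label{t:factors}
For a profinite group $A$ the following are equivalent:
\begin{enumerate}
\item[\textup{(a)}] $A$ is isomorphic to a free factor of a free profinite
group of finite rank;
\item[\textup{(b)}] there is an $n$ such that
$v(K):=|K|^n/|\Hom(A,K)|$ is a positive integer for every finite group
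$K$, and $v(H)\le v(K)$ whenever $H\le K$.
\end{enumerate}
Moreover, there is an absolute constant $c$ such that \textup{(b)} makes
$A$ a free factor of $\hF_{n+c}$.
\end{bigthm}

The criterion is met by groups that are far from free. For a prime $p$ and
$m\ge1$, take the free profinite group on $x,y_1,\dots,y_m$ and replace
the normal closure of $y_1,\dots,y_m$ by its maximal pro-$p$ quotient. We
call the resulting group $A(p,m)$. It is an extension of a pro-$p$ group
by $\hZ$, and so it is prosoluble.

\begin{bigthm}\label{t:exotic}
Let $c$ be the constant of Theorem~\ref{t:factors}. Then:
\begin{enumerate}
\item[\textup{(a)}] $A(p,m)$ is freely indecomposable and not free, and it
is a free factor of $\hF_{m+c+1}$;
\item[\textup{(b)}] every free profinite group of finite rank is a free
profinite product of at most $c+1$ freely indecomposable groups;
\item[\textup{(c)}] $\hF_{2c+1}$ has $2^{\aleph_0}$ pairwise
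non-isomorphic free factors.
\end{enumerate}
\end{bigthm}

Since $\hF_n$ is also the free product of $n$ copies of $\hZ$, neither the
factors of a profinite Grushko decomposition nor their number is an
invariant of the group. To our knowledge, no non-free free factor of a
free profinite group of finite rank was known before.

For a large class of groups, uniqueness fails in no other way. Call a
profinite group \emph{elliptic} if it fixes a vertex whenever it acts on a
profinite tree with trivial edge stabilizers. Finite groups are elliptic,
and so are the OE-groups of \cite{BPZ}, which are the profinite
counterpart of one-ended groups.

\begin{bigthm}\label{t:kurosh}
Let $G=G_1\amalg\dots\amalg G_k\amalg\hF_n$, where the $G_i$ are finitely
generated elliptic profinite groups. Up to isomorphism, the free factors
of $G$ are exactly the groups $\bigl(\coprod_{i\in I}G_i\bigr)\amalg A_0$,
where $I\subseteq\{1,\dots,k\}$ and $A_0$ is a free factor of $\hF_n$.
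\end{bigthm}

The profinite completion of any finitely generated virtually free group
has this form (see Remark~\ref{r:vfree}).

To prove Theorem~\ref{t:factors} we build a complement of $A$ from the
numbers of homomorphisms that it is required to have. M\"obius inversion
predicts its numbers of epimorphisms, and the complement exists as soon as
no prediction is negative. The formalism is that of the Eulerian functions
of Hall \cite{Hall} and Gasch\"utz \cite{Gaschutz}; for the related problem
of constructing a random group from its average numbers of epimorphisms,
see Sawin and Wood \cite{SW}. The main difficulty is at non-abelian chief
factors, where the prediction must be shown to be divisible by the order
of a group of automorphisms (Proposition~\ref{p:divisible}). We use the
classification of finite simple groups. We do not compute $c$, and we do
not know the least $n$ for which $\hF_n$ has a non-free free factor
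(\textit{cf.} Example~\ref{ex:rank3}).

\medskip\bigskip

\noindent\textbf{Notation.}
Homomorphisms of profinite groups are continuous, subgroups are closed,
and $\amalg$ is the free profinite product. The letters $p$, $\ell$ and
$r$ denote primes, $C_p$ is the group of order $p$, and $\varphi$ is
Euler's function. For a set of primes $\pi$ with complement $\pi'$, the
$\pi$-part of an integer $n$ is $n_\pi$. A finite group is
\emph{$\ell$-soluble} if each of its composition factors has order $\ell$
or order prime to $\ell$.

For a profinite group $G$ and a finite group $K$ we put
\[
h_G(K):=|\Hom(G,K)|\qquad\text{and}\qquad \kappa(K):=|K| .
\]
Thus $h_{G\amalg H}=h_Gh_H$ and $h_{\hF_n}=\kappa^n$.

Let $E\to Q$ be an epimorphism of finite groups. A \emph{supplement} is a
subgroup of $E$ that maps onto $Q$, and $\Aut_Q(E)$ is the group of
automorphisms of $E$ that induce the identity on $Q$. A subgroup of a
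fibre product $G\times_QE$ is \emph{subdirect} if it maps onto both $G$
and $E$. The group of $1$-cocycles with values in a module $V$ is
$Z^1(Q,V)$. The set of fixed points of $g$ in a set $\Omega$ is
$\Omega^g$. For profinite groups and trees we follow \cite{RZ} and
\cite{Ribes}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary Results}\label{s:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section contains what we need about profinite groups, profinite trees
and finite simple groups. All our isomorphisms will come from the
following fact.

\begin{prop}[\textnormal{\textit{cf.}} {\cite[Thm.~3.2.9]{RZ}}]
\label{p:count}
Let $G$ and $H$ be profinite groups with $G$ finitely generated. If
$h_G=h_H$, then $G\cong H$.
\end{prop}

Indeed, $h_G$ determines the numbers of epimorphisms from $G$ to finite
groups, so $G$ and $H$ have the same finite quotients. That is the
hypothesis of the cited theorem.

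\begin{thm}[\cite{ZM}; \textnormal{\textit{cf.}}
{\cite[Chs.~4 and 6]{Ribes}}]\label{t:trees}
\leavevmode
\begin{itemize}
\item[\textup{(a)}] A free profinite product $A\amalg B$ acts on a
profinite tree with trivial edge stabilizers, the vertex stabilizers being
the conjugates of $A$ and $B$.
\item[\textup{(b)}] A finite group acting on a profinite tree fixes a
vertex. A profinite group that fixes two distinct vertices fixes an edge.
\end{itemize}
\end{thm}

Next we quote three consequences of the classification.

\begin{thm}\label{t:cfsg}
\leavevmode
\begin{itemize}
\item[\textup{(a)}] \textup{(\cite[Thm.~7.1.1]{GLS})}
If $S$ is a non-abelian finite simple group, then $\Out(S)$ is soluble.
\item[\textup{(b)}] \textup{(\cite[Thm.~A]{AG})}
If $V$ is a faithful simple $\mathbb F_pQ$-module for a finite group $Q$,
then $|H^1(Q,V)|<|V|$.
\item[\textup{(c)}] \textup{(\cite[Thm.~1.4]{LPS}; \textit{cf.} Pyber's
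theorem in \cite{Lubotzky})}
There is an integer $a$ such that every finite group has at most $t^a$
core-free maximal subgroups of index $t$, for each $t\ge2$.
\end{itemize}
\end{thm}

\emph{From now on $c:=\max\{10,a+2\}$.} In particular
$\sum_{t\ge2}t^{a-c}<1$.

We shall also need an estimate for centralizers of automorphisms.

\begin{lemma}\label{l:simple}
Let $S$ be a non-abelian finite simple group and let $g\in\Aut(S)$ be an
$\ell$-element such that $C_S(g)$ is not $\ell$-soluble. Let $\bar g$ be
the image of $g$ in $\Out(S)$, and let $D$ be an $\ell$-subgroup of
$\Out(S)$ having $\gen{\bar g}$ as a normal subgroup. Then
$|D:\gen{\bar g}|\le |C_S(g)|_\ell^{\,6}$.
\end{lemma}

\begin{proof}
Put $\nu=|C_S(g)|_\ell$, so that $\nu\ge2$. Alternating groups, sporadic
groups and the Tits group have $|\Out(S)|\le4$. So we may assume that $S$
is of Lie type in characteristic $r$.

We recall the description of $\Aut(S)$ from \cite[\S2.5]{GLS}. There is a
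simple algebraic group $\bG$ of adjoint type with a group of abstract
automorphisms $\mathcal A=\bG\rtimes(\gen\psi\times\Sigma)$. Here $\Sigma$
is the group of graph automorphisms, of order dividing $6$, and $\psi$ is
the standard Frobenius map over $\mathbb F_r$, except for $B_2$ and $F_4$
with $r=2$ and $G_2$ with $r=3$, where $\psi$ is its square root. Let
$\deg\colon\mathcal A\to\mathbb Z$ be the exponent of $\psi$. Elements of
degree zero are algebraic automorphisms, and elements of positive degree
are Steinberg endomorphisms. For some $\sigma\in\gen\psi\times\Sigma$ of
positive degree we have
\[
S=O^{r'}(\bG^\sigma)\qquad\text{and}\qquad
\Aut(S)=C_{\mathcal A}(\sigma)/\gen\sigma .
\]
The normal subgroup $O=\bG^\sigma/S$ of $\Out(S)$ has order at most $4$
unless $\bG$ has type $A$. In type $A$ it is cyclic, and an element of
degree $i\ge0$ acts on it as the power $\pm r^i$.

The preimage of $\gen g$ in $C_{\mathcal A}(\sigma)$ is abelian, and its
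subgroup of elements of degree zero embeds in $\gen g$. So this preimage
is $\gen\tau\times\gen x$, where $\tau$ has degree $f>0$ and $x$ is an
algebraic automorphism of $\ell$-power order. Hence $C_S(g)$ is a normal
subgroup of $C_{\bG}(x)^\tau$ with abelian quotient.

The index of $\gen{\bar g}O$ in $\Out(S)$ divides $6f$. The homomorphism
$y\mapsto[y,\bar g]$ maps $D\cap O$ into $\gen{\bar g}\cap O$, and its
kernel lies in $C_O(\bar g)$. Therefore
\[
|D:\gen{\bar g}|=|DO:\gen{\bar g}O|\,|D\cap O:\gen{\bar g}\cap O|
\le (6f)_\ell\,|C_O(\bar g)|_\ell .
\]
In type $A$ the order of $C_O(\bar g)$ divides $r^{2f}-1$, because $\tau$
acts trivially on this group. So it is enough to prove that
$f_\ell\le\nu^2$ and, in type $A$, that $(r^{2f}-1)_\ell\le\nu^2$.

\medskip
\noindent Case 1. \textit{$\ell=r$.}
\medskip

Only the first inequality needs a proof. The number of $\tau$-stable Borel
subgroups of $\bG$ is prime to $r$, so $x$ normalizes one of them. Let
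$\mathbf U$ be its unipotent radical. If $\Sigma$ is trivial, then
$x\in\mathbf U$. Otherwise $\bG$ is simply laced and $Z(\mathbf U)$ is a
single root subgroup, on which $x$ acts by a scalar of $r$-power order. In
both cases $x$ centralizes $Z(\mathbf U)$. So $C_S(g)$ contains the
$r$-group $Z(\mathbf U)^\tau$, which has order at least $r^{f/2}$. Thus
$\nu^2\ge r^f\ge f$.

\medskip
\noindent Case 2. \textit{$\ell\ne r$.}
\medskip

Now $x$ is semisimple, so $C_{\bG}(x)^\circ$ is reductive and the
component group of $C_{\bG}(x)$ is abelian \cite[\S\S8--9]{Steinberg}. Let
$T$ be a non-abelian composition factor of $C_S(g)$ of order divisible by
$\ell$. It comes from a $\tau$-orbit, of length $i$ say, of simple
components of $C_{\bG}(x)^\circ$. So $T$ is of Lie type with parameter
$q=r^{fi}$, or $q=r^{fi/2}$ when $\psi$ is a square root of the Frobenius
map. (For Suzuki and Ree groups $q$ is irrational.) In any case $s=q^2$ is
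a power of $r^f$. Let $t$ be the order of $s$ modulo $\ell$.

We claim that $(s^t-1)_\ell$ divides $2|T|$. By the order formulas
\cite[\S2.2]{GLS}, $s-1$ divides $2|T|$, which settles the case $t=1$. If
$t>1$, then $\ell$ is odd and does not divide the order of the centre of
the simply connected version of $T$. It divides one of the factors
$q^j\pm1$ of the order formula, or the factor $q^8+q^4+1$ for ${}^3D_4$.
That factor has the same $\ell$-part as $s^j-1$, or as $s^6-1$,
respectively. The claim follows.

Write $s^t=z^{f_\ell}$ with $z$ an integer. Then $z\equiv1\pmod\ell$, and
so $f_\ell$ divides $s^t-1$. Hence $f_\ell\le2\nu\le\nu^2$. In type $A$
the number $r^{2f}-1$ divides $s-1$, which gives the second inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups with prescribed numbers of homomorphisms}\label{s:weights}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our aim here is the existence theorem, Theorem~\ref{t:realize}, which will
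supply the complements in Theorems~\ref{t:factors} and~\ref{t:exotic}.

Let $\cC$ be a class of finite groups closed under subgroups, quotients
and extensions. When no class is named, $\cC$ consists of all finite
groups. A \emph{weight} on $\cC$ is an isomorphism invariant $w$, with
positive integer values, such that $w(E)=w(N)w(E/N)$ for every normal
subgroup $N$ of a group $E$ in $\cC$. A profinite group $X$
\emph{realizes} $w$ if $h_X=w$ on $\cC$.

Given $w$, we attach an integer $e(E,Q)=e_w(E,Q)$ to each epimorphism
$E\to Q$ in $\cC$ with kernel $N$ by the recursion
\begin{equation}\label{e:def}
\sum_{H}e(H,Q)=w(N),
\end{equation}
where $H$ runs over the supplements in $E$. The integer $e(E,Q)$ depends
on $w$ only through its values on the subgroups of $N$, and $e(Q,Q)=1$. We
abbreviate $e(K,\{1\})$ to $e(K)$. If $X$ realizes $w$, then $e(K)$ is the
number of epimorphisms from $X$ to $K$.

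\begin{lemma}\label{l:formal}
Let $w$ be a weight on $\cC$, and let $E\to Q$ be an epimorphism in $\cC$
with kernel $N$.
\begin{itemize}
\item[\textup{(a)}] We have $e(E)=e(E,Q)\,e(Q)$.
\item[\textup{(b)}] Let $G\to Q$ be another epimorphism in $\cC$, and let
$s(G)$ be the number of epimorphisms $G\to E$ over $Q$. Then
\[
e(E,Q)=s(G)+\sum_H e(H,G),
\]
where $H$ runs over the subdirect subgroups of $G\times_QE$ with
$|H|>|G|$.
\item[\textup{(c)}] If $X$ realizes $w$, then every homomorphism $X\to Q$
has exactly $w(N)$ lifts to $E$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $L\le Q$ let $f(L)$ be the sum of $e(H)$ over the subgroups $H$ of
$E$ with image $L$. Then
$\sum_{L'\le L}f(L')=w(N)w(L)=w(N)\sum_{L'\le L}e(L')$, so that
$f(L)=w(N)e(L)$ by induction. Take $L=Q$, compare with \eqref{e:def}, and
use induction on $|E|$.

(b) For a supplement $L$ in $E$ let $f(L)$ be the sum of $e(H,G)$ over all
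subdirect subgroups $H$ of $G\times_QL$. Applied to $G\times_QL\to G$,
equation \eqref{e:def} says that the sum of $f(L')$ over the supplements
$L'\le L$ is $w(L\cap N)$. Hence $f(L)=e(L,Q)$. The subdirect subgroups of
$G\times_QE$ of order $|G|$ are the graphs of the epimorphisms counted by
$s(G)$, and each contributes $1$ to $f(E)$.

(c) Let $a_\phi$ be the number of lifts of $\phi\colon X\to Q$. There are
$w(Q)$ such $\phi$, and
\[
\sum a_\phi=w(E)=w(Q)w(N),\qquad
\sum a_\phi^2=w(E\times_QE)=w(Q)w(N)^2 .
\]
So $\sum(a_\phi-w(N))^2=0$.
\end{proof}

For $n\ge1$ consider the following property of a weight.
\begin{itemize}
\item[$(\mathrm P_n)$] If $E\to Q$ has kernel of order at most $n$ and
$e(Q)\ne0$, then $e(E,Q)\ge0$.
\end{itemize}
By Lemma~\ref{l:formal}(a), it holds for all $n$ if and only if $e(K)\ge0$
for all $K$ in $\cC$.

\begin{lemma}\label{l:saturate}
Let $w$ be a weight on $\cC$.
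\begin{itemize}
\item[\textup{(a)}] Suppose that $(\mathrm P_n)$ holds. If $E\to Q$ has
kernel of order at most $n$ and $e(Q)\ne0$, then $|\Aut_Q(E)|$ divides
$e(E,Q)$.
\item[\textup{(b)}] If $e(K)\ge0$ for all $K$ in $\cC$, then $w$ is
realized by a pro-$\cC$ group.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E\to Q$ be as in (a), and let $G\to Q$ be an epimorphism with
$e(G)\ne0$. In Lemma~\ref{l:formal}(b) each map $H\to G$ has kernel of
order at most $n$, so all the terms $e(H,G)$ are non-negative. Thus
\begin{equation}\label{e:bound}
s(G)\le e(E,Q).
\end{equation}
If the inequality is strict, then $e(H,G)\ne0$ for one of these groups
$H$, and so $e(H)\ne0$. Moreover $s(H)>s(G)$, because the projection
$H\to E$ does not factor through $G$. Repeating this step, we arrive at an
epimorphism $G'\to G$ with $e(G')\ne0$ and $s(G')=e(E,Q)$.

For (a), start from $G=Q$ and note that $\Aut_Q(E)$ acts freely on the
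epimorphisms $G'\to E$ over $Q$.

For (b), list the groups in $\cC$ as $K_1,K_2,\dots$ and take $Q=\{1\}$.
We obtain epimorphisms $\dots\to G_2\to G_1\to\{1\}$ such that
$e(G_i)\ne0$ and $G_i$ has exactly $e(K_i)$ epimorphisms to $K_i$. By
\eqref{e:bound}, so has $G_j$ for all $j\ge i$. Hence $\varprojlim G_i$
has exactly $e(K)$ epimorphisms to each $K$ in $\cC$, and it realizes $w$
by \eqref{e:def}.
\end{proof}

Abelian chief factors are treated by the method of Gasch\"utz
\cite{Gaschutz}. If $N$ is an abelian minimal normal subgroup of $E$ and
$Q=E/N$, then the proper supplements are the complements of $N$. Therefore
\begin{equation}\label{e:abelian}
e(E,Q)=\begin{cases}
w(N)-|Z^1(Q,N)| & \text{if $E$ splits over $N$,}\\
w(N) & \text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{l:abelian}
Let $w$ be a weight on a class $\cC$ that contains the soluble groups, and
let $Q\in\cC$.
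\begin{itemize}
\item[\textup{(a)}] Suppose that $e(Q)\ne0$ and $w(C_p)=p^d$, where
$d\ge2$, or $d\ge1$ and $Q$ is soluble. Then $|Z^1(Q,V)|\le w(V)$ for
every finite $\mathbb F_pQ$-module $V$. In particular, $e(E,Q)\ge0$
whenever the kernel of $E\to Q$ is a minimal normal $p$-subgroup.
\item[\textup{(b)}] If $Q$ is soluble and $|Z^1(Q,V)|\le w(V)$ for all
finite simple $Q$-modules $V$, then $e(Q)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) As $Z^1(Q,-)$ is left exact, we may assume that $V$ is simple. We use
induction on $|Q|$. If $V$ is faithful, then $|Z^1(Q,V)|\le|V|^2$ by
Theorem~\ref{t:cfsg}(b). If moreover $Q$ is soluble, then $H^1(Q,V)=0$ and
$|Z^1(Q,V)|\le|V|$, since $Q$ is either trivial or has a normal
$p'$-subgroup with no non-zero fixed vectors.

If $V$ is not faithful, choose a minimal normal subgroup $M$ of $Q$ acting
trivially, and put $\bar Q=Q/M$ and $\mathbb F=\operatorname{End}_Q(V)$.
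By Lemma~\ref{l:formal}(a), both $e(\bar Q)$ and $e(Q,\bar Q)$ are
non-zero. Consider the exact sequence
\[
0\to Z^1(\bar Q,V)\to Z^1(Q,V)\to\Hom_Q(M,V).
\]
If the last map is zero, we are done by induction. Otherwise a cocycle
that is non-zero on $M$ yields an isomorphism $Q\cong V\rtimes\bar Q$ over
$\bar Q$, and $|Z^1(Q,V)|=|\mathbb F|\,|Z^1(\bar Q,V)|$. By induction and
\eqref{e:abelian} we then have $|Z^1(\bar Q,V)|<w(V)$. Both sides of this
inequality are powers of $|\mathbb F|$, so $|Z^1(Q,V)|\le w(V)$.

(b) Let $N$ be a minimal normal subgroup of $Q$. By induction $e(Q/N)>0$.
If $Q$ splits over $N$, then $|Z^1(Q/N,N)|<|Z^1(Q,N)|\le w(N)$. So
$e(Q,Q/N)>0$ in both cases of \eqref{e:abelian}.
\end{proof}

We turn to a non-abelian minimal normal subgroup
$N=S_1\times\dots\times S_k$ of a finite group $E$, where the $S_i$ are
simple, and we put $Q=E/N$. Let $g\in\Aut_Q(E)$ and $y\in E$. Since
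$y^{-1}y^g\in N$ and $N$ has trivial centre,
\begin{equation}\label{e:commute}
y\in C_E(g)\iff\text{$y$ and $g$ induce commuting automorphisms of $N$.}
\end{equation}
So we may regard $\Aut_Q(E)$ as a subgroup of $\Aut(N)$ containing $N$.
Its image in $\Out(N)$ centralizes that of $E$. As $E$ is transitive on
the factors $S_i$, the permutation group induced on them by $\Aut_Q(E)$ is
semiregular.

\begin{lemma}\label{l:normalizer}
Let $P$ be an $\ell$-subgroup of $\Aut_Q(E)$, and let $g\in P$ be such
that $C_N(g)$ is not $\ell$-soluble. If $z$ is the number of elements of
$P$ that generate a $P$-conjugate of $\gen g$, then $|P|$ divides
$z\,|C_N(g)|^8$.
\end{lemma}

\begin{proof}
Put $\nu=|C_N(g)|_\ell$ and $R=N_P(\gen g)$. Since
$z=|P:R|\,\varphi(|\gen g|)$, it suffices to show that
$\ell\,|R:\gen g|\le\nu^8$.

Suppose that $g$ has $j$ cycles on the simple factors, represented by
$S_1,\dots,S_j$, and let $g_0=g^{k/j}$. Then
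$C_N(g)\cong\prod_{i\le j}C_{S_i}(g_0)$, and we may assume that
$C_{S_1}(g_0)$ is not $\ell$-soluble. Since $\ell$ divides $|S_i|$, it
divides each $|C_{S_i}(g_0)|$. Thus $\ell j\le\ell^j\le\nu$.

Let $R_0$ be the kernel of the action of $R$ on the set of simple factors,
and let $R_1=R\cap N$. By semiregularity, $|R:\gen gR_0|\le j$ and
$\gen g\cap R_0=\gen{g_0}$. An element of $R_0$ that is inner on $S_1$ is
inner on every $S_i$, because it commutes with $E$ in $\Out(N)$. So
$R_0/R_1$ embeds in $\Out(S_1)$, and Lemma~\ref{l:simple} gives
$|R_0:\gen{g_0}R_1|\le\nu^6$. Finally, the $R_1$-conjugates of $g$ lie in
$g(R_1\cap\gen g)$, whence $|R_1:R_1\cap\gen g|\le|C_{R_1}(g)|\le\nu$. The
product of these three indices is $|R:\gen g|$, so
$\ell\,|R:\gen g|\le\ell j\nu^7\le\nu^8$.
\end{proof}

\textit{For the rest of this section $v$ is a weight on all finite groups
that satisfies the three conditions below, $w:=\kappa^cv$, and $e=e_w$.}
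\begin{itemize}
\item[\textbf{W1.}] For every prime $p$, the number $v(C_p)$ is a power of
$p$.
\item[\textbf{W2.}] If $H\le K$, then $v(H)\le v(K)$.
\item[\textbf{W3.}] For every prime $\ell$, every power $q$ of $\ell$ and
every finite group $N$, there is a realizable weight $\omega$ such that
$\omega(C_p)\ge v(C_p)$ for all $p$, and $\omega(T)\equiv v(T)\pmod q$ for
all sections $T$ of $N$ of order prime to $\ell$.
\end{itemize}

We first extend the approximation in \textbf{W3} to $\ell$-soluble groups.

\begin{lemma}\label{l:model}
Let $\ell$, $q$ and $N$ be as in \textup{\textbf{W3}}. There is a weight
$u$ on the class of $\ell$-soluble groups, realized by an inverse limit
$X_0$ of such groups, for which $p^8u(C_p)\ge w(C_p)$ for all $p$, and
$|K|^8u(K)\equiv w(K)\pmod q$ for all $\ell$-soluble subgroups $K$ of $N$.
\end{lemma}

\begin{proof}
Take $\omega$ from \textbf{W3}. The weight $\omega_1=\kappa^{c-8}\omega$
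is realizable. Define $u$ by its values on simple groups:
$u(C_\ell)=\ell^{c-8}v(C_\ell)$, and $u(T)=\omega_1(T)$ if $|T|$ is prime
to $\ell$. The inequalities and the congruences are then clear.

By Lemma~\ref{l:saturate}(b), it is enough to show that
$0\le e_u(K)\le e_{\omega_1}(K)$ for every $\ell$-soluble $K$. We use
induction on $|K|$. Let $M$ be a minimal normal subgroup of $K$ and put
$Q=K/M$. If $e_u(Q)=0$, then $e_u(K)=0\le e_{\omega_1}(K)$. Suppose that
$0<e_u(Q)\le e_{\omega_1}(Q)$. If $|M|$ is prime to $\ell$, then
$e_u(K,Q)=e_{\omega_1}(K,Q)$, which is non-negative because $\omega_1$ is
realizable. Otherwise $M$ is an $\ell$-group, and
$0\le e_u(K,Q)\le e_{\omega_1}(K,Q)$ by Lemma~\ref{l:abelian}(a) and
\eqref{e:abelian}; here we use $c-8\ge2$. Now apply
Lemma~\ref{l:formal}(a).
\end{proof}

The next proposition carries Lemma~\ref{l:saturate}(a) one step beyond the
range in which positivity is already known.

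\begin{prop}\label{p:divisible}
Let $N$ be a non-abelian minimal normal subgroup of $E$, of order $n$, and
put $Q=E/N$. If $e(Q)\ne0$ and $w$ satisfies $(\mathrm P_{n-1})$, then
$|\Aut_Q(E)|$ divides $e(E,Q)$.
\end{prop}

\begin{proof}
Let $P$ be a Sylow $\ell$-subgroup of $\Aut_Q(E)$. For $g\in P$ put
$m(g)=w(C_N(g))$ if $C_E(g)N=E$, and $m(g)=0$ otherwise. By \eqref{e:def},
$m(g)$ is the sum of $e(H,Q)$ over the supplements $H\le C_E(g)$. Hence
\[
\sum_{g\in P}m(g)=\sum_H|C_P(H)|\,e(H,Q),
\]
with $H$ running over all supplements. The $P$-orbit of a proper
supplement $H$ contributes $|P:N_P(H)|\,|C_P(H)|\,e(H,Q)$. This is
divisible by $|P|$, by Lemma~\ref{l:saturate}(a), since $N_P(H)/C_P(H)$
embeds in $\Aut_Q(H)$. The term $H=E$ is $e(E,Q)$. So we have to prove
that
\begin{equation}\label{e:goal}
\sum_{g\in P}m(g)\equiv0\pmod{|P|}.
\end{equation}
We shall compare $m$ with the permutation character of a finite $P$-set
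$\Omega$. Take $u$ and $X_0$ from Lemma~\ref{l:model} with $q=|P|$.

\medskip
\noindent Step 1. \textit{Construction of $\Omega$.}
\medskip

Write $N=N_1\times\dots\times N_t$, where each $N_i$ is the product of the
simple factors in one $P$-orbit. The group $E$ permutes the $N_i$
transitively, so $Q_1=N_E(N_1)/N$ has index $t$ in $Q$. Let $L$ be the
image of $N_E(N_1)$ in $\Aut(N_1)$, and put $R=L/N_1$. This is a quotient
of $Q_1$. The permutation group induced by $R$ on the simple factors of
$N_1$ centralizes a transitive $\ell$-group. So it is semiregular on a set
of $\ell$-power size, and is itself an $\ell$-group. By
Theorem~\ref{t:cfsg}(a), $R$ is soluble.

Let $X$ be the free profinite product of $\hF_{7t+1}$ and $t$ copies of
$X_0$. It realizes the weight $\kappa^{7t+1}u^t$ on $\ell$-soluble groups,
and it has finitely many homomorphisms to any finite group. Let $V$ be a
finite simple $R$-module, and let $W$ be the $Q$-module coinduced from the
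$Q_1$-module $V$. Shapiro's lemma in degrees $0$ and $1$, together with
Lemma~\ref{l:abelian}(a), gives
\[
|Z^1(R,V)|\le|Z^1(Q_1,V)|=|V|^{1-t}|Z^1(Q,W)|
\le|V|^{1-t}w(V)^t\le|V|^{7t+1}u(V)^t .
\]
By Lemma~\ref{l:abelian}(b) there is an epimorphism $\phi\colon X\to R$.

Let $\Omega_1$ be the set of lifts of $\phi$ to $L$. For $2\le i\le t$
choose $y_i\in E$ with $N_1^{y_i}=N_i$, and let $\Omega_i$ be the set of
isomorphisms $N_1\to N_i$ induced by the elements of $y_iN$. As $P$
normalizes each $N_i$ and acts trivially on $E/N$, it acts on each
$\Omega_i$ by conjugation. Put $\Omega=\Omega_1\times\dots\times\Omega_t$.

\medskip
\noindent Step 2. \textit{If $\Omega^g\ne\emptyset$, then $C_E(g)N=E$.}
\medskip

A fixed point of $g$ provides $g$-equivariant isomorphisms
$\theta_i\in\Omega_i$ for $i\ge2$; let $\theta_1$ be the identity of
$N_1$. It also provides a lift of $\phi$ to $C_L(g)$, so that
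$C_L(g)N_1=L$. Let $y\in E$ and suppose that $N_i^y=N_{i'}$. The composite
of $\theta_i$, conjugation by $y$, and $\theta_{i'}^{-1}$ belongs to $L$,
so it differs from a $g$-equivariant map by an inner automorphism. Hence
there is $z_{i'}\in N_{i'}$ such that conjugation by $yz_{i'}$ is
$g$-equivariant on $N_i$. Then $yz_1\cdots z_t$ lies in $C_E(g)$, by
\eqref{e:commute}.

\medskip
\noindent Step 3. \textit{The difference $\delta(g)=m(g)-|\Omega^g|$ is
divisible by $|C_N(g)|^8$. If $C_N(g)$ is $\ell$-soluble, it is also
divisible by $|P|$.}
\medskip

By Step 2 we may assume that $C_E(g)N=E$. Put $C=C_{N_1}(g)$. Each coset
$y_iN$ meets $C_E(g)$. Hence $C_N(g)\cong C^t$, and $|\Omega_i^g|=|C|$ for
$i\ge2$. Moreover, $C_L(g)$ maps onto $R$ with kernel $C$, and
$\Omega_1^g$ is the set of lifts of $\phi$ to $C_L(g)$. Thus
\[
|\Omega^g|=|C|^{t-1}\,|C|^{7t+1}\,b_1\cdots b_t
=|C_N(g)|^8\,b_1\cdots b_t ,
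\]
where $b_i$ is the number of lifts of the restriction of $\phi$ to the
$i$-th copy of $X_0$. Since $|C_N(g)|^8$ divides $w(C_N(g))$, the first
assertion follows. If $C$ is $\ell$-soluble, then so is $C_L(g)$, and
$b_i=u(C)$ by Lemma~\ref{l:formal}(c). In that case
$|\Omega^g|=|C_N(g)|^8u(C_N(g))\equiv m(g)\pmod{|P|}$.

\medskip

Both $\delta(g)$ and the isomorphism type of $C_N(g)$ depend only on the
$P$-conjugacy class of $\gen g$. We group the elements of $P$ according to
this class. By Step~3 and Lemma~\ref{l:normalizer}, the sum of $\delta$
over each group is divisible by $|P|$. The sum $\sum_{g\in P}|\Omega^g|$
is $|P|$ times the number of orbits of $P$ in $\Omega$. This proves
\eqref{e:goal}.
\end{proof}

\begin{thm}\label{t:realize}
If a weight $v$ satisfies \textup{\textbf{W1}--\textbf{W3}}, then there is
a profinite group $B$ with $h_B=\kappa^cv$.
\end{thm}

\begin{proof}
By Lemma~\ref{l:saturate}(b) we must show that $w=\kappa^cv$ satisfies
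$(\mathrm P_n)$ for all $n$. Property $(\mathrm P_1)$ is trivial. Assume
$(\mathrm P_{n-1})$, and let $E\to Q$ have kernel $N$ of order $n$, with
$e(Q)\ne0$. We prove that $e(E,Q)\ge0$ by induction on $|Q|$.

If $N$ is not a minimal normal subgroup, then $E\to Q$ factors as
$E\to E'\to Q$ with two smaller kernels. By Lemma~\ref{l:formal}(a),
either $e(E')=0$ and $e(E,Q)=0$, or $e(E,Q)=e(E,E')\,e(E',Q)\ge0$. If $N$
is an abelian minimal normal subgroup, we apply Lemma~\ref{l:abelian}(a).
So let $N$ be a non-abelian minimal normal subgroup.

\medskip
\noindent Case 1. \textit{$N$ is the only minimal normal subgroup of $E$.}
\medskip

Every proper supplement $H$ lies in a maximal subgroup $M$ of $E$ with
$MN=E$, and such an $M$ is core-free. Also $e(H,Q)\ge0$ by
$(\mathrm P_{n-1})$. Using \eqref{e:def} for $E$ and for each $M$, then
\textbf{W2}, and then Theorem~\ref{t:cfsg}(c), we get
\[
w(N)-e(E,Q)\le\sum_Mw(M\cap N)\le w(N)\sum_M|E:M|^{-c}
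\le w(N)\sum_{t\ge2}t^{a-c}<w(N).
\]

\medskip
\noindent Case 2. \textit{$E$ has a minimal normal subgroup $M\ne N$.}
\medskip

Put $\bar E=E/M$ and $\bar Q=E/MN$, so that $E=Q\times_{\bar Q}\bar E$ and
$e(\bar Q)\ne0$. The kernel of $\bar E\to\bar Q$ is a minimal normal
subgroup isomorphic to $N$. So the only subdirect subgroup of this fibre
product that is larger than $Q$ is $E$ itself. By Lemma~\ref{l:formal}(b),
\[
e(E,Q)=e(\bar E,\bar Q)-s,
\]
where $s$ is the number of epimorphisms $Q\to\bar E$ over $\bar Q$. We
have $e(\bar E,\bar Q)\ge0$ by induction, so we may assume that $s\ne0$.
The kernel of $Q\to\bar Q$ is a minimal normal subgroup, and therefore
these epimorphisms are isomorphisms. It follows that
$s=|\Aut_{\bar Q}(\bar E)|$ and $e(\bar E,\bar Q)=e(Q,\bar Q)\ne0$. By
Proposition~\ref{p:divisible}, $e(\bar E,\bar Q)$ is a positive multiple
of $s$. Hence $e(E,Q)\ge0$.
\end{proof}

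%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free factors}\label{s:factors}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this last section we prove the three theorems of the Introduction. The
first lemma shows that divisibility alone forces $h_A$ to be a weight. Its
proof begins with a special case of a theorem of P\'olya \cite{Polya} on
the prime divisors of recurrence sequences.

\begin{lemma}\label{l:weight}
Let $A$ be a profinite group such that $h_A(K)$ is finite and divides
$|K|^n$ for every finite group $K$. Then $h_A$ is a weight. If $A$ is
non-trivial, then $h_A(C_p)\ge p$ for every prime $p$.
\end{lemma}

\begin{proof}
Let $E\to Q$ be an epimorphism of finite groups with kernel $N$. Let
$a_1,\dots,a_t$ be the numbers of lifts to $E$ of those homomorphisms
$A\to Q$ that have a lift. The trivial homomorphism is among them, with
$h_A(N)$ lifts. Then $\sum_ia_i^j$ is the number of homomorphisms from $A$
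to the $j$-fold fibre power of $E$ over $Q$, so all its prime divisors
divide $|E|$. The same holds for $\sum_ib_i^j$, where
$b_i=a_i/\gcd(a_1,\dots,a_t)$. Let $j\ge t$ be divisible by $\varphi(p^t)$
for every prime $p$ dividing $|E|$. Modulo $p^t$, the sum $\sum_ib_i^j$ is
congruent to the number of $b_i$ prime to $p$, which lies between $1$ and
$t$. So the sum is not divisible by $p^t$. It is therefore bounded for
infinitely many $j$, and all $b_i$ equal $1$. We conclude that a
homomorphism $A\to Q$ has either no lift or exactly $h_A(N)$ lifts.

Applying this to split extensions, we get
\begin{equation}\label{e:cocycles}
|Z^1(A,V)|=h_A(C_p)^{\dim V}
\end{equation}
for every finite $A$-module $V$ over $\mathbb F_p$. Hence the left exact
functor $Z^1(A,-)$ is exact on these modules. So $H^2(A,V)\to H^2(A,W)$ is
injective for every such module $W\supseteq V$. Letting $W$ exhaust the
coinduced module of $V$, we find that $H^2(A,V)=0$. Thus $A$ has
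cohomological dimension at most $1$, that is, $A$ is projective
\cite[\S\S7.5--7.6]{RZ}. So every homomorphism $A\to Q$ lifts, and
$h_A(E)=h_A(N)h_A(Q)$.

If $A$ is non-trivial, it acts non-trivially on some $V$. This module has
a non-zero coboundary, so the power $h_A(C_p)$ of $p$ is not $1$, by
\eqref{e:cocycles}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:factors}]
We saw in the Introduction that (a) implies (b). Assume (b). By
Lemma~\ref{l:weight}, $v=\kappa^n/h_A$ is a weight, and it clearly
satisfies \textbf{W1} and \textbf{W2}. Given a power $q$ of $\ell$, put
\[
\omega=\kappa^nh_A^{\varphi(q)-1}=v\,h_A^{\varphi(q)} .
\]
This weight is realized by the free product of $\hF_n$ and $\varphi(q)-1$
copies of $A$, and $\omega\ge v$. If $|T|$ is prime to $\ell$, then so is
$h_A(T)$, and hence $\omega(T)\equiv v(T)\pmod q$. So \textbf{W3} holds.

Theorem~\ref{t:realize} yields a profinite group $B$ with $h_B=\kappa^cv$.
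Then $h_{A\amalg B}=\kappa^{n+c}$, and $A\amalg B\cong\hF_{n+c}$ by
Proposition~\ref{p:count}.
\end{proof}

To apply the criterion to $A(p,m)$ we count its homomorphisms. The two
cancellations in the proof are familiar from the theory of $p$-subgroup
complexes. The first is of the kind used by Kn\"orr and Robinson
\cite{KR}, and the second comes from Bux's proof \cite{Bux} of Webb's
conjecture on the orbit space of that complex.

\begin{prop}\label{p:sylow}
For every finite group $K$ we have $h_{A(p,m)}(K)=|K|\,|K|_p^m$.
\end{prop}

\begin{proof}
A tuple $(x,y_1,\dots,y_m)$ in $K$ defines a homomorphism from $A(p,m)$ if
and only if some $p$-subgroup of $K$ contains all the $y_i$ and is
normalized by $x$. The poset of such subgroups is either empty or has a
least element. So the sum of $(-1)^t$ over its chains
$\gamma=(P_0<\dots<P_t)$, with $t\ge0$, is $0$ in the first case and $1$
in the second. Let $K_\gamma$ be the stabilizer of $\gamma$ under
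conjugation. Summing over all tuples, we obtain
\[
h_{A(p,m)}(K)=\sum_\gamma(-1)^t|K_\gamma|\,|P_0|^m
=|K|\sum_{[\gamma]}(-1)^t|P_0|^m .
\]
Here $\gamma$ runs over all chains of $p$-subgroups of $K$, the trivial
subgroup being allowed, and $[\gamma]$ over their conjugacy classes.

Suppose that some $P_i$ is not normal in $P_t$, and take $i$ maximal. The
normal closure $R$ of $P_i$ in $P_t$ satisfies $P_i<R\le P_{i+1}$ and
$R\ne P_t$. Insert $R$ into $\gamma$ if it is absent, and delete it if it
is present. This is an involution that commutes with conjugation, keeps
$P_0$ and changes the sign. So these chains cancel.

In each remaining chain $P_t$ is a normal subgroup of $K_\gamma$. If it is
not a Sylow $p$-subgroup of $K_\gamma$, append one to $\gamma$. The new
chain is well defined up to conjugation, its terms are normal in its last
term, and that term is Sylow in its stabilizer. Conversely, suppose that
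$t\ge1$ and that $P_t$ is Sylow in $K_\gamma$. Let $\gamma'$ be obtained
by deleting $P_t$. Then $K_\gamma$ is the normalizer of $P_t$ in
$K_{\gamma'}$, so $P_t$ is Sylow in $K_{\gamma'}$, and $\gamma$ arises from
$\gamma'$ in the way just described. So these classes cancel in pairs.

The chains left over have $t=0$, with $P_0$ Sylow in its normalizer and
hence in $K$. They form one class, which contributes $|K|_p^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exotic}]
(a) Let $A=A(p,m)$. By Proposition~\ref{p:sylow} we have
$|K|^{m+1}/h_A(K)=|K|_{p'}^m$. So Theorem~\ref{t:factors} gives
$\hF_{m+c+1}\cong A\amalg B$ for some $B$. Let $\ell\ne p$. The group $A$
is not free, because $h_A(C_p)=p^{m+1}$ and $h_A(C_\ell)=\ell$. By
Lemma~\ref{l:weight}, every non-trivial free factor $X$ of $A$ has
$h_X(C_\ell)\ge\ell$. So $A$ is freely indecomposable.

(b) If $n\le c+1$, write $\hF_n$ as a free product of $n$ copies of $\hZ$.
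Otherwise $n=m+c+1$ with $m\ge1$, and $\hF_n\cong A\amalg B$ as above.
Here $h_B(C_p)=p^c$. By Lemma~\ref{l:weight}, a free decomposition of $B$
has at most $c$ non-trivial factors. In a decomposition with the greatest
number of them, all are freely indecomposable.

(c) Let $\pi$ be a set of primes and put $v(K)=|K|_\pi$. Conditions
\textbf{W1} and \textbf{W2} are clear. Given $\ell$, $q$ and $N$, let
$\rho$ be the set of primes in $\pi$ that divide $|N|$, and let $i>|\rho|$
be a multiple of $\varphi(q)$. The weight $\omega(K)=|K|^i|K|_\rho$ is
realized by the free product of $\hF_{i-|\rho|}$ and the groups $A(p,1)$
with $p\in\rho$, and it has the properties required in \textbf{W3}. So
Theorem~\ref{t:realize} gives a profinite group $B_\pi$ with
$h_{B_\pi}(K)=|K|^c|K|_\pi$. By Proposition~\ref{p:count},
$B_\pi\amalg B_{\pi'}\cong\hF_{2c+1}$. The numbers $h_{B_\pi}(C_p)$
determine $\pi$.
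\end{proof}

\begin{rmk}\rm
The failure of uniqueness by itself does not depend on the classification
of finite simple groups. Propositions~\ref{p:count} and~\ref{p:sylow} give
\[
A(p,m)\amalg A(p,m')\cong A(p,m+m')\amalg\hZ ,
\]
and all four factors are freely indecomposable by Lemma~\ref{l:weight}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{t:kurosh}]
The groups listed are clearly free factors of $G$. Conversely, let
$G=A\amalg B$. By Theorem~\ref{t:trees}(a), each $G_i$ has a conjugate
$G_i'$ in $A$ or in $B$. Let $I$ be the set of $i$ with $G_i'\le A$. Let
$A_0$ be the quotient of $A$ by the normal closure of the $G_i'$ with
$i\in I$, and let $B_0$ be the quotient of $B$ by the normal closure of
the remaining $G_i'$. Factoring out all the $G_i$ from $G$, we see that
$A_0\amalg B_0\cong\hF_n$.

Now count, in each of the two decompositions of $G$, the homomorphisms to
a finite group that are trivial on $G_i$ for all $i\in I$. This gives
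\[
h_{A_0}h_B=\frac{h_G}{\prod_{i\in I}h_{G_i}}
=\frac{h_Ah_B}{\prod_{i\in I}h_{G_i}} .
\]
So $h_A=h_{A_0}\prod_{i\in I}h_{G_i}$. As $A$ is finitely generated,
Proposition~\ref{p:count} completes the proof.
\end{proof}

\begin{rmk}\label{r:vfree}\rm
Let $\Gamma$ be a finitely generated virtually free group. It is the
fundamental group of a finite graph of finite groups \cite{KPS}. Deleting
the edges with trivial group, we can write
$\widehat\Gamma=G_1\amalg\dots\amalg G_k\amalg\hF_n$, where each $G_i$ is
the profinite fundamental group of a finite connected graph of finite
groups with no trivial edge group. Such a group is elliptic. Indeed, let
it act on a profinite tree with trivial edge stabilizers. By
Theorem~\ref{t:trees}(b), each non-trivial finite subgroup fixes exactly
one vertex. So the vertex groups all fix the same vertex, and the stable
letters fix it too. Hence Theorem~\ref{t:kurosh} applies to
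$\widehat\Gamma$.
\end{rmk}

We close with an example in rank $3$. It shows that the constant in
Theorem~\ref{t:factors} must be greater than $1$, and that a non-abelian
simple group is responsible for this.

\begin{example}\label{ex:rank3}\upshape
Let $A=A(5,1)$, which satisfies condition (b) of Theorem~\ref{t:factors}
with $n=2$. A complement of $A$ in a free group of rank $3$ would have to
realize the weight $w(K)=|K|\,|K|_{5'}$. On soluble groups $e_w\ge0$, by
Lemmas~\ref{l:formal}(a) and~\ref{l:abelian}(a). So, by
Lemma~\ref{l:saturate}(b), $A$ is a factor in a free prosoluble product
decomposition of the free prosoluble group of rank $3$.

On the other hand, Hall's formula \cite{Hall} for the alternating group
$\mathfrak A_5$ reads
\begin{align*}
e_w(\mathfrak A_5)&=w(\mathfrak A_5)-5w(\mathfrak A_4)-6w(D_{10})
-10w(D_6)+20w(C_3)+60w(C_2)-60\\
&=720-720-120-360+180+240-60=-120,
\end{align*}
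where $D_{2k}$ is the dihedral group of order $2k$. No profinite group has
a negative number of epimorphisms to $\mathfrak A_5$. So $A$ is a free
factor of $\hF_{c+2}$, but not of $\hF_3$.
\end{example}

\end{document}
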